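# Dyson Brownian Motion and Gaussian Multiplicative Chaos at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove space-time Fisher–Hartwig asymptotics for the stationary Dyson Brownian motion at every inverse temperature $\beta>0$. The formula covers root and jump singularities, has an explicit constant, and holds for singularities as close as $(\log N)^A/N$. It extends a theorem of Keles, who treated $\beta=2$ and separation $N^{-1+\kappa}$.

As a consequence, powers of the characteristic polynomial converge to Gaussian multiplicative chaos throughout the subcritical phase, both in space-time and at a fixed time. We also find the leading order of the space-time maximum. In place of determinantal formulas, the proof uses a local coupling with independent circular dynamics.

## 1. Introduction

### 1.1 Background and motivation

Consider a Gaussian field in dimension $d$ with covariance $v\log(1/|\mathbf p-\mathbf q|)+O(1)$. When $v<2d$, its renormalized exponential is a nontrivial random measure, the Gaussian multiplicative chaos (GMC) of Kahane [Kah, Ber, Sha]. Webb [Web] obtained this measure from the characteristic polynomial of random unitary matrices, and the GUE was treated in [BWW, CFLW]. These works rest on asymptotics of determinants with Fisher–Hartwig singularities; see [Kra, Cha] for the Hermitian case.

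For general $\beta$, the theory is most advanced on the circle. Lambert and Najnudel [LN] proved convergence to GMC for the circular $\beta$-ensemble (C$\beta$E). Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] recently proved its Fisher–Hartwig formula, conjectured in [FF]. On the real line, the results we know of include even integer moments [SF], pathwise bulk asymptotics [LP], and part of the subcritical phase for $\beta=1,4$ [Kiv]. Cipolloni and Landon [CiL] treated non-Hermitian matrices with independent entries. All of these results concern a single time.

Two dynamical results are known, both for $\beta=2$: that of Bourgade and Falconet [BF] for unitary Brownian motion, and that of Keles [Kel] for the Hermitian Ornstein–Uhlenbeck process. Both decouple the singularities through a determinantal kernel, and [Kel] singles out this step as the obstacle to other values of $\beta$. We remove this obstacle.

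### 1.2 Main results

Fix $\beta>0$, and let $\lambda_1\le\dots\le\lambda_N$ be the stationary solution of
$$d\lambda_k=\sqrt{\frac2{\beta N}}\,dB_k+\Big(\frac1N\sum_{m\ne k}\frac1{\lambda_k-\lambda_m}-\frac{\lambda_k}2\Big)dt.\tag{1.1}$$
At each time its law is the Gaussian $\beta$-ensemble, with density proportional to $\prod_{k<m}|\lambda_k-\lambda_m|^\beta e^{-\beta N\sum\lambda_k^2/4}$. Let $\rho(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$ and
$$S_t(f)=\sum_kf(\lambda_k(t))-N\int f\rho,\qquad L_t(z)=S_t(\log(z-\cdot))\quad(\Im z\ge0),$$
with arguments in $[0,\pi]$. For $\zeta=\gamma-\mathrm ib$, the weight $e^{\Re\zeta L_t(E)}$ is a deterministic multiple of
$$\prod_k|E-\lambda_k(t)|^\gamma\, e^{\pi b\,\#\{k:\lambda_k(t)>E\}}.$$
Here and below, $\Re\zeta L$ means $\Re(\zeta L)$.

To describe the limit, let $\mathsf a_n(t)$, $n\ge1$, be independent Gaussian processes with
$$\mathbb E\mathsf a_n(t)=\Big(\frac1\beta-\frac12\Big)\mathbf 1_{n\text{ even}},\qquad \operatorname{Cov}(\mathsf a_n(t),\mathsf a_n(s))=\frac n{2\beta}e^{-n|t-s|/2}.$$
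Write $z=\omega+\omega^{-1}$ with $|\omega|\ge1$, so that $\omega=e^{\mathrm i\theta}$ at $E=2\cos\theta$, $\theta\in(0,\pi)$. If $f(2\cos\theta)=\sum_{n\ge0}\hat f_n\cos n\theta$, set
$$\mathcal S_t(f)=\sum_{n\ge1}\hat f_n\mathsf a_n(t),\qquad \mathcal L_t(z)=-\sum_{n\ge1}\frac2n\mathsf a_n(t)\omega^{-n}=\mathfrak m(z)+W_t(z).$$
The mean is $\mathfrak m(z)=(\frac1\beta-\frac12)\log(1-\omega^{-2})$. The centered part satisfies $\overline{W_t(z)}=W_t(\bar z)$ and
$$\mathbb E\,W_t(z)W_s(z')=-\frac2\beta\log\Big(1-\frac{e^{-|t-s|/2}}{\omega\omega'}\Big).\tag{1.2}$$
On the real axis, $\Re\zeta W$ is log-correlated with $v=|\zeta|^2/\beta$. We write $\mu_\zeta$ for its GMC on $\Omega_1=\{0\}\times(-2,2)$ or on $\Omega_2=\mathbb R\times(-2,2)$.

**Theorem 1.1.** *Let $\beta>0$, $d\in\{1,2\}$, $\Re\zeta\ge0$ and $|\zeta|^2<2d\beta$. The processes (1.1) can be constructed on the same space as $W$ so that, for every bounded measurable $\psi$ with compact support in $\Omega_d$,*
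$$\int_{\Omega_d}\psi\,\frac{e^{\Re\zeta L_t(E)}}{\mathbb Ee^{\Re\zeta L_t(E)}}\longrightarrow\mu_\zeta(\psi)\qquad\text{in }L^1.$$

This follows from our main result, which needs two more definitions. The first is the constant
$$\mathcal G_\beta(\zeta)=\lim_{M\to\infty}M^{-|\zeta|^2/2\beta}\prod_{k=0}^{M-1}\frac{\Gamma(1+\frac{k\beta}2)\,\Gamma(1+\frac{k\beta}2+\Re\zeta)}{|\Gamma(1+\frac{k\beta}2+\frac\zeta2)|^2}.\tag{1.3}$$
For the second, fix $C_0,\Upsilon>0$ and put $I_\Upsilon=[-2+\Upsilon,2-\Upsilon]$. Let $\mathscr F_D$ be the set of real $f\in C^4(\mathbb R)$ such that, for some $E\in I_\Upsilon$,
$$|f^{(n)}(x)|\le C_0\big(1+(D/N+|x-E|)^{-n}\big),\qquad 1\le n\le4.$$
This class contains linear functions, as well as bumps and logarithms in the bulk at any scale between $D/N$ and $1$.

**Theorem 1.2.** *There is an absolute constant $A$ with the following property. Fix $\beta,C_0,\Upsilon>0$ and $J\in\mathbb N$, and let $(\log N)^A\le D\le N$. Suppose that:*

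- *the points $(t_j,E_j)\in\mathbb R\times I_\Upsilon$, $j\le J$, have mutual distances at least $D/N$;*
- *$\Re\zeta_j\ge0$ and $|\zeta_j|\le C_0$;*
- *$S=\sum_iS_{s_i}(f_i)$ has at most $C_0\log N$ terms, with $s_i\in\mathbb R$ and $f_i\in\mathscr F_D$.*

*Put $\mathcal S=\sum_i\mathcal S_{s_i}(f_i)$ and $\Phi_j=\Re\zeta_jW_{t_j}(E_j)$. Then, uniformly in these data,*
$$\begin{aligned}\log\mathbb E\exp\Big(\sum_j\Re\zeta_jL_{t_j}(E_j)+S\Big)={}&\sum_j\log\mathcal Z_N(\zeta_j,E_j)+\mathbb E\mathcal S+\tfrac12\operatorname{Var}\mathcal S\\&+\sum_j\operatorname{Cov}(\Phi_j,\mathcal S)+\sum_{j<j'}\operatorname{Cov}(\Phi_j,\Phi_{j'})+O(D^{-c_\beta}),\end{aligned}$$
*where $c_\beta=\frac1{400}\min(1,2/\beta)$ and*
$$\mathcal Z_N(\zeta,2\cos\theta)=\mathcal G_\beta(\zeta)\,(4N\sin^2\theta)^{|\zeta|^2/2\beta}\exp\Re\Big[\Big(\big(\tfrac1\beta-\tfrac12\big)\zeta-\frac{\zeta^2}{2\beta}\Big)\log(1-e^{-2\mathrm i\theta})\Big].$$

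**Remark.** The covariances are defined as boundary values. With $r=e^{-|t_j-t_{j'}|/2}$,
$$\operatorname{Cov}(\Phi_j,\Phi_{j'})=-\frac1\beta\Re\Big[\zeta_j\bar\zeta_{j'}\log(1-re^{-\mathrm i(\theta_j-\theta_{j'})})+\zeta_j\zeta_{j'}\log(1-re^{-\mathrm i(\theta_j+\theta_{j'})})\Big],$$
$$\operatorname{Cov}(\Phi_j,\mathcal S_s(f))=-\frac1\beta\sum_{n\ge1}\hat f_n\,e^{-n|t_j-s|/2}\,\Re(\zeta_je^{-\mathrm in\theta_j}).$$

For $\beta=2$ one has $\mathcal G_2(\zeta)=|G(1+\zeta/2)|^2/G(1+\Re\zeta)$, with $G$ the Barnes function. We then recover [Kel, Theorem 1.4], whose jump function is ours plus a linear test function. Theorem 1.2 goes further in three respects:

1. It holds for every $\beta>0$, including the colliding regime $\beta<1$.
2. Separations and test-function scales may be polylogarithmic multiples of $1/N$. This is new for $\beta=2$ as well.
3. At a single time, it gives the Fisher–Hartwig formula for the Gaussian $\beta$-ensemble with real exponents. To our knowledge this was open for general $\beta$, as was the case $d=1$ of Theorem 1.1 for every $\beta\ne2$.

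We do not treat negative root exponents or separations below $(\log N)^A/N$. For the static circular ensemble, [CMNN] covers both.

**Theorem 1.3.** *Let $\beta>0$, let $\mathcal A\subset\Omega_2$ be compact with positive area, and let $\zeta\in\{1,\mathrm i,-\mathrm i\}$. Then $\max_{\mathcal A}\Re\zeta L_t(E)/\log N\to2/\sqrt\beta$ in probability.*

The case $\beta=2$ is in [Kel], and the static analogue is in [BLZ].

### 1.3 Organization and techniques

Section 2 approximates $L$ above the microscopic scale by a Wiener integral of the driving noise. Section 3 does the same for the circular dynamics.

In Section 4 we attach to each singularity a small circular system, which shares the noise of (1.1) inside a space-time box. Near the singularity, the two configurations then agree up to a random translation. The two log-characteristic polynomials differ by Gaussian variables built from the noise outside the boxes. The translation contains a Gaussian part of variance $\asymp\log D$, and averaging over it turns each local factor into an exact C$\beta$E moment. Since the circular systems are independent, this decouples the singularities and identifies the constant in one step. Section 5 proves the theorems.

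Several ingredients come from earlier work.

- The method of characteristics follows [HL, Bou].
- Coupling through common noise, and using Gaussian fluctuations to remove the resulting translation, come from fixed energy universality [BEYY, LSY].
- Relaxation towards Poisson averages adapts the maximum principle of [Bou]. We implement it with a high-power energy, which tolerates collisions.
- Decorrelation through independent noises is used in [CES].
- The closest strategy is that of [CiL], which separates local and global parts of a determinant by Dyson dynamics.
- Fixing the constant with a circular ensemble is done in [BF, Kel].

### 1.4 Notations

Constants $c,C$ may depend on $\beta,C_0,\Upsilon,J$, and $N$ is large. We use the scales
$$\ell=\lfloor D^{1/20}\rfloor,\qquad M=\ell^5,\qquad\varphi=\ell^{1/100},\qquad\epsilon=\ell^{-1/3},\qquad\eta=\ell^{-1/6}.$$
An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c(\log N)^{10}}$. We write $U\prec\vartheta$ if $\|U\|_q\le C(q\log N)^{a}\vartheta$ for all $q\ge2$, with $a$ absolute.

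We take $A$ so large that $\varphi^{1/2}$ exceeds each of the finitely many powers of $\log N$ that occur. By Markov's inequality with $q=(\log N)^{10}$, the bound $U\prec\vartheta$ then implies $|U|\le\varphi^{1/2}\vartheta$ w.o.p. Finally, $P_y(x)=y/(\pi(x^2+y^2))$.

## 2. Rigidity and Gaussian approximation

For every $\beta>0$, equation (1.1) and its circular analogue have unique ordered strong solutions, with inverse gaps locally integrable in time [CL1, CL2]. Itô's formula therefore applies in its usual form. Both are gradient diffusions with convex potential, and are reversible for their Gibbs measures [ASZ].

Let $\xi$ be a white noise on $\mathbb R\times[-2,2]$ with intensity $ds\,\rho(x)dx$. Split $[-2,2]$ into $N$ consecutive *cells* of $\rho$-mass $1/N$, and let $dB_k$ be $\sqrt N$ times the integral of $\xi$ over cell $k$. By convexity, two solutions of (1.1) with this noise approach each other at rate $e^{-t/2}$. Hence the stationary solution at time $t$ is a function of $\xi$ before time $t$.

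With $U_n$ the Chebyshev polynomials of the second kind, we realize $\mathsf a_n$ as
$$\mathsf a_n(t)=\mathbb E\mathsf a_n+\frac n{\sqrt{2\beta}}\int_{s<t}e^{-n(t-s)/2}U_{n-1}(x/2)\,\xi(ds,dx).\tag{2.1}$$
Let $z_r=e^{r/2}\omega+e^{-r/2}\omega^{-1}$. Since $(z-x)^{-1}=\sum_{n\ge1}U_{n-1}(x/2)\omega^{-n}$,
$$W_t(z)=-\sqrt{\frac2\beta}\int_{s<t}\frac{\xi(ds,dx)}{z_{t-s}-x}.\tag{2.2}$$

### 2.1 Rigidity

Define
$$\mathcal N_t(x)=\#\{k:\lambda_k(t)\le x\}-N\int_{-\infty}^x\rho,\qquad\mathcal K_t=1+\sup_x|\mathcal N_t(x)|+\sum_k(|\lambda_k(t)|-3)_+.$$
Integration by parts gives $L_t(z)=\int\mathcal N_t(x)(z-x)^{-1}dx$. In particular, $\Im L_t=-\pi\mathcal N_t$ on $\mathbb R$.

**Lemma 2.1.** *For all $q\ge2$, $\|\mathcal K_t\|_q\le C\sqrt q(\log N)^2$. Moreover, $\max_k|\lambda_k(t)|\le3$ w.o.p.*

*Proof.* We use the following facts from [BMP, Theorem 1.1, Remark 1.3, Corollaries 1.5 and 1.6], valid for all $\beta>0$:

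- $\|L'(E+\mathrm iy)\|_q\le C\sqrt q/y$ for $|E|\le2$ and $0<y\le y_0$, where $y_0$ is a constant;
- $\sup|\mathcal N|\le C(\log N)^2$ with probability tending to one;
- $\mathbb P(\max|\lambda_k|>3)\le Ce^{-c\sqrt N}$.

Minus the log-density has Hessian at least $\beta N/2$. By Gaussian concentration, a linear statistic of a $C$-Lipschitz function is therefore within $C\sqrt q$ of its median in $L^q$. This bounds the last term of $\mathcal K$. It also gives $\|\Im L(E+\mathrm iy_0)\|_q\le C\sqrt q(\log N)^2$, and integrating $L'$ extends this bound to $E+\mathrm i/N$.

Next,
$$|\arg(E+\mathrm i/N-x)-\arg(E-x)|\le\frac CN+\frac CN\int_{1/N}^{y_0}\frac{dy}{(x-E)^2+y^2}.$$
Summed over the particles, the integrand is at most $(CN+|L'(E+\mathrm iy)|)/y$. Hence $\|\Im L(E+\mathrm i/N)-\Im L(E)\|_q\le C\sqrt q\log N$.

Apply these bounds at the $N+1$ cell endpoints. By monotonicity, $\sup|\mathcal N|$ exceeds its maximum over these points by at most $1$. A union bound with Gaussian tails concludes the proof. ∎

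With $y=\Im z$, we have
$$|L_t(z)|+|L_t'(z)|\le C\mathcal K_t/y,\qquad|L_t''(z)|\le C\mathcal K_t/y^2.$$
Since $|E-\lambda|\le|E+\mathrm iy-\lambda|$ and $\rho$ is bounded, we also have
$$\Re L_t(E)\le\Re L_t(E+\mathrm iy)+CNy.\tag{2.3}$$
Thus $\Re\zeta_jL_t(E_j)$ and $|S_t(f_i)|$ are at most $C\mathcal K_t\log N$.

By Lemma 2.1 and Hölder's inequality, the exponential in Theorem 1.2 has second moment at most $e^{C(\log N)^8}$. The same will be true of every exponential below, while all main terms are at least $e^{-C(\log N)^3}$. **By Cauchy–Schwarz, we may therefore restrict expectations to events of overwhelming probability**, and we do so without further comment.

We also need continuity in time, which follows from the forward–backward decomposition of [LZ]. On $[0,T]$, the reversed process solves (1.1) with some Brownian motion $\hat B$. Subtracting the two equations cancels the drift:
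$$2(\lambda_k(t)-\lambda_k(0))=\sqrt{2/(\beta N)}\,\big(B_k(t)-B_k(0)-\hat B_k(T)+\hat B_k(T-t)\big).$$
For fixed $T$ and a given $h\ge N^{-10}$, it follows that w.o.p.
$$|\lambda_k(t)-\lambda_k(s)|\le\varphi\sqrt{h/N}\qquad\text{for all }k\text{ and all }s,t\in[0,T]\text{ with }|t-s|\le h.\tag{2.4}$$

### 2.2 Approximation along the characteristics

**Proposition 2.2.** *For $\Im z>0$, let $\mathcal I(z)=N^{-1}\int_0^\infty(\Im z_r)^{-2}dr$. Then*
$$L_t(z)-\mathcal L_t(z)\prec\mathcal I(z)^{1/2}+\mathcal I(z).$$

Since $\Im z_r=\Im z\cosh\frac r2+\Im\sqrt{z^2-4}\,\sinh\frac r2$, we always have $\mathcal I\le1/(Ny^2)$. If $|\Re z|\le2-\Upsilon/4$, then $\mathcal I\le C/(Ny)$.

*Proof.* Put $\Sigma=\sum_k(z-\lambda_k)^{-1}=N/\omega+L'$. Symmetrization gives
$$\sum_{k\ne m}\frac1{(z-\lambda_k)(\lambda_k-\lambda_m)}=\frac{\Sigma^2+\Sigma'}2.$$
Itô's formula then yields
$$dL_s(z)=-\sqrt{\frac2{\beta N}}\sum_k\frac{dB_k}{z-\lambda_k}+\Big[\frac{\sqrt{z^2-4}}2L'-\frac{(L')^2}{2N}+\Big(\frac1\beta-\frac12\Big)\Big(\frac{L''}N-\frac1{\omega^2-1}\Big)\Big]ds.$$
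Along $s\mapsto z_{t-s}$, the first drift term cancels. Integrate over $s\in[t-T,t]$ and let $T\to\infty$, so that $L_{t-T}(z_T)\to0$. The deterministic term integrates to $\mathfrak m(z)$. By Minkowski's inequality and Lemma 2.1, the remaining drift is $\prec\mathcal I(z)$.

The martingale term is (2.2) with $x$ replaced by $\lambda_{k(x)}(s)$, where $k(x)$ labels the cell containing $x$. The set of $x$ for which a given point $u$ lies between $x$ and $\lambda_{k(x)}$ has $\rho$-mass $|\mathcal N(u)|/N$. Therefore
$$\int|h(\lambda_{k(x)})-h(x)|^2\rho(x)dx\le\frac2N\|h\|_\infty\|h'\|_1\sup|\mathcal N|.\tag{2.5}$$
With $h(x)=(z_{t-s}-x)^{-1}$, the right side is at most $C\mathcal K_s/(N(\Im z_{t-s})^2)$. By the Burkholder–Davis–Gundy inequality, whose constant is $C\sqrt q$, the martingale term differs from $W_t(z)$ by $\prec\mathcal I(z)^{1/2}$. ∎

**Corollary 2.3.** *If $f\in\mathscr F_D$, then $|S_t(f)-\mathcal S_t(f)|\le\varphi D^{-1/2}$ w.o.p. Moreover,*
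$$\sum_{n\ge1}|\hat f_n|+\Big(\sum_{n\geq 1} n\hat f_n^2\Big)^{1/2}\le C(\log N)^2,\qquad\sum_{n\geq 1} n|\hat f_n|\le C\frac ND\log N.\tag{2.6}$$

*Proof.* By Lemma 2.1, only the restriction of $f$ to $[-3,3]$ matters. A dyadic partition around $E$ writes $f-f(E)$ there as a sum of $O(\log N)$ pieces $g$, one for each scale $\varepsilon=2^mD/N\le C$. Each piece is supported within $4\varepsilon$ of $E$ and satisfies $\|g^{(n)}\|_\infty\le C\varepsilon^{-n}\log N$ for $0\le n\le4$. Hence $|\hat g_n|\le C\min(\varepsilon,\varepsilon^{-3}n^{-4})\log N$, which gives (2.6).

Let $\tilde g$ be the third-order quasi-analytic extension of $g$, cut off at height $\varepsilon$. Then $|\bar\partial\tilde g|\le C|y|^3\varepsilon^{-4}\log N$. The Helffer–Sjöstrand formula gives $S_t(g)=-\frac1\pi\int_{\mathbb C}\bar\partial\tilde g\,L_t'$. The same formula relates $\mathcal S_t(g)$ to $\mathcal L_t'$, because
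$$\mathcal L_t'(z)=\sum_{n\ge1}\frac{2\mathsf a_n(t)}\pi\int_0^\pi\frac{\cos n\theta\,d\theta}{z-2\cos\theta}.$$
Now apply Proposition 2.2 and Cauchy's estimate on discs of radius $|y|/2$. Use $\mathcal I\le C/(N|y|)$ when $\varepsilon\le\Upsilon/20$, and $\mathcal I\le1/(Ny^2)$ otherwise. In both cases the integrals converge and give $S_t(g)-\mathcal S_t(g)\prec D^{-1/2}$. ∎

## 3. The circular dynamics

### 3.1 Definition and Gaussian approximation

Fix $|c_0|\le1$, and let cell $k$ be the unit interval centered at $c_k=c_0+k$. Let $\xi^Y$ be a standard white noise on $\mathbb R\times(\mathbb R/M\mathbb Z)$, and let $dB_k$ be its integral over cell $k$. Consider ordered sequences with $Y_{k+M}=Y_k+M$ that solve
$$dY_k=\sqrt{2/\beta}\,dB_k+\sum_{n\ge1}\Big(\frac1{Y_k-Y_{k-n}}+\frac1{Y_k-Y_{k+n}}\Big)d\tau.$$
The drift equals $\sum_m\frac\pi M\cot\frac\pi M(Y_k-Y_m)$, summed over the other $M-1$ residues. So $Y$ is the circular Dyson Brownian motion.

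Let $\bar Y=M^{-1}\sum_{k=1}^M(Y_k-c_k)$. We start $Y$ at time $-T=-M(\log N)^2$ from the density $\prod_{k<m\le M}|\sin\frac\pi M(Y_k-Y_m)|^\beta$ on the hyperplane $\bar Y=0$, independently of the noise. The process has three properties.

**(P1)** $Y-\bar Y$ is stationary, reversible and independent of $\bar Y$. The process $\bar Y$ is a Brownian motion with variance $2/(\beta M)$ per unit time, so $\bar Y(\tau)\prec1$ on $[-T,0]$.

**(P2)** The law of $(Y,\xi^Y)$ is invariant under $Y_k\mapsto Y_{k+1}-1$, $\xi^Y(\tau,a)\mapsto\xi^Y(\tau,a+1)$. This map fixes $\bar Y$.

**(P3)** Translating $Y(\tau)$ by an independent uniform variable in an interval of length one gives the C$\beta$E on $\mathbb R/M\mathbb Z$. Indeed, the Gibbs density is translation invariant, and relabeling changes $\bar Y$ by an integer.

Define
$$\Lambda^Y_\tau(Z)=\sum_{k=1}^M\log(1-e^{2\pi\mathrm i(Z-Y_k)/M}),\qquad\mathcal N^Y_\tau(x)=\max\{k:Y_k\le x\}+c_0+\tfrac12-x,$$
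and $\mathsf k(Z)=\frac\pi M(\cot\frac{\pi Z}M+\mathrm i)$. Then $\Im\Lambda^Y=-\pi(\mathcal N^Y+\bar Y)$ on $\mathbb R$, and
$$\Lambda^Y(Z)=\int_0^M\mathsf k(Z-x)\mathcal N^Y(x)\,dx,\qquad(\Lambda^Y)'(Z)=-\int_{\mathbb R}\frac{\mathcal N^Y(x)}{(Z-x)^2}\,dx.$$

We write $\mathbb E^\circ$ for expectation under the C$\beta$E, and $\Lambda$ for the corresponding function. By the Morris integral (see [BNR] or [CMNN, Section 2]), $\mathbb E^\circ e^{\Re\zeta\Lambda(0)}$ equals the finite product in (1.3) whenever $\Re\zeta\ge0$. Its $k$-th factor is $1+|\zeta|^2/(2\beta k)+O(k^{-2})$. So for bounded $\zeta$,
$$\mathbb E^\circ e^{\Re\zeta\Lambda(0)}=\mathcal G_\beta(\zeta)M^{|\zeta|^2/2\beta}\big(1+O(1/M)\big).\tag{3.1}$$

**Lemma 3.1.** *The variable $\mathcal K^\circ=1+\sup_{\mathbb R}|\Im\Lambda^Y_\tau|$ satisfies $\|\mathcal K^\circ\|_q\le C\sqrt q\log N$. For $\tau\in[-\ell^2,0]$ and $\Im Z=\ell$, we have $\Lambda^Y_\tau(Z)-W^Y_\tau(Z)\prec\ell^{-1/2}$, where*
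$$W^Y_\tau(Z)=-\sqrt{\frac2\beta}\int_{s<\tau}\mathsf k(Z+\mathrm i\pi(\tau-s)-a)\,\xi^Y(ds,da).$$

*Proof.* For $x\ge1$,
$$\frac{\Gamma(x)^2}{|\Gamma(x+\mathrm ib/2)|^2}=\prod_{n\ge0}\Big(1+\frac{b^2}{4(x+n)^2}\Big)\le e^{b^2/2x}.$$
Hence $\mathbb E^\circ e^{b\Im\Lambda(0)}\le e^{Cb^2\log M}$ for all real $b$. The function $\Im\Lambda(x)-\pi x$ is nonincreasing, so a union bound over $M$ points controls the supremum. By (P3) and translation invariance of $\mathcal K^\circ$, this proves the first claim.

Itô's formula and the addition formula for the cotangent give
$$d\Lambda^Y(Z)=-\sqrt{2/\beta}\sum_k\mathsf k(Z-Y_k)\,dB_k+\Big[\mathrm i\pi(\Lambda^Y)'-\tfrac12((\Lambda^Y)')^2+\big(\tfrac1\beta-\tfrac12\big)(\Lambda^Y)''\Big]d\tau.$$
Integrate along $s\mapsto Z+\mathrm i\pi(\tau-s)$ over $[-T,\tau]$. The initial term, and the part of $W^Y$ before time $-T$, are $\prec e^{-c(\log N)^2}$. The remaining drift is $\prec\int_0^\infty(\ell+r)^{-2}dr=1/\ell$.

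At height $y$ we have $|\mathsf k|\le1/y$ and $\int_0^M|\mathsf k'|\le\pi/y$. The periodic version of (2.5) therefore bounds the martingale error by $\prec\ell^{-1/2}$. ∎

The Fourier series of $\mathsf k$ gives
$$\mathbb E|W_0^Y(\mathrm i\ell)|^2=-\tfrac2\beta\log(1-e^{-4\pi\ell/M}),\qquad\mathbb EW^Y_0(\mathrm i\ell)^2=0.\tag{3.2}$$

### 3.2 Submicroscopic smoothing

For $\zeta=\gamma-\mathrm ib$ and $0\le y\le1$, put $V_y(x)=\exp(\gamma\Re\Lambda(x+\mathrm iy)+b\Im\Lambda(x))$. Define
$$V^-(x)=V_0(x)\mathbf 1_{\operatorname{dist}(x,Y)\ge\eta},\qquad V^+(x)=V_\eta(x-\epsilon\operatorname{sgn}b).$$
The analogue of (2.3) and the integral formula for $\Lambda$ give $V_y(x)\le e^{C\mathcal K^\circ\log M}$ for all $x$. Jensen's inequality gives $\mathbb E^\circ V_y(0)\ge1$.

**Lemma 3.2.** *We have*
$$\mathbb E^\circ V^-(0)\ge(1-\ell^{-1/20})\,\mathbb E^\circ V_0(0),\qquad\mathbb E^\circ V^+(0)\le(1+\ell^{-1/20})\,\mathbb E^\circ V_0(0).$$

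*Proof.* Let $\mathbb P_y$ be the C$\beta$E reweighted by $V_y(0)$. We first show that
$$\mathbb P_y(\operatorname{dist}(0,Y)<s)\le\varphi s,\qquad0<s\le1.\tag{3.3}$$
Represent the particles in $[-M/2,M/2)$. Each carries a weight $e^{\mathsf u(x)}$. Away from $0$, the function $\mathsf u$ is the sum of an even function increasing in $|x|$ and a function of slope $-\pi b/M$.

Let $u$ be the odd function equal to $\min(x/s,1,(2-x)_+)$ for $x\ge0$. Since $u(0)=0$, integration by parts produces no boundary term:
$$\mathbb E_y\Big[\sum_k(u'+u\mathsf u')(Y_k)+\beta\sum_{k<m}(u(Y_k)-u(Y_m))\tfrac\pi M\cot\tfrac\pi M(Y_k-Y_m)\Big]=0.$$
There are at most $C\mathcal K^\circ$ particles in $[-3,3]$. The first sum is therefore at least $s^{-1}\#\{k:|Y_k|<s\}-C\mathcal K^\circ$. A pair inside $[-3,3]$ contributes at least $-\beta$, because $u'\ge-1$. All other pairs together contribute at least $-C(\mathcal K^\circ)^2\log M$. The two bounds on $V_y$ above, with Lemma 3.1, show that $\mathbb E_y(\mathcal K^\circ)^2$ is at most a fixed power of $\log N$. This proves (3.3).

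Taking $y=0$ and $s=\eta$ gives the first claim. For the second, take $y=\eta$ and $s=\ell^{-1/12}$. By (3.3), we may restrict to $\operatorname{dist}(0,Y)\ge s$ at a relative cost $O(\varphi s)$. On that event,
$$\frac{V_\eta(0)}{V_0(0)}\le\prod_k\Big(1+\frac{C\eta^2}{Y_k^2}\Big)^{\gamma/2}\le e^{C\mathcal K^\circ\eta^2/s^2},$$
which is $1+O(\varphi\ell^{-1/6})$ w.o.p. ∎

## 4. Local coupling

### 4.1 Relaxation to a translation

The next lemma upgrades agreement of local averages to agreement of individual particles. It needs no lower bound on the gaps.

**Lemma 4.1.** *Let $(X_k)$ and $(Y_k)$, $|k|\le2\ell^3$, be ordered continuous adapted processes on $[-\ell^2,0]$. Let $\delta$ be measurable at time $-\ell^2$. Suppose that, for $|k|\le\ell^3$,*
$$dX_k=\sqrt{2/\beta}\,dB_k+\Big(\sum_{0<|m-k|\le\ell^2}\frac1{X_k-X_m}+F_k^X\Big)d\tau,$$
*and that $Y$ satisfies the same equation with the same $B_k$ and forcing $F_k^Y$. Suppose that w.o.p., at all times, $|X_k-k|,|Y_k-k|,|\delta|\le\varphi$ for all $k$, and that for $|k|\le\ell^3$,*
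$$|F^X_k|,|F^Y_k|\le\varphi\ell^{-2},\qquad\Big|\sum_{0<|m-k|\le\ell^2}P_\ell(m-k)(X_m-Y_m-\delta)\Big|\le\varphi\ell^{-1/2}.\tag{4.1}$$
*Then w.o.p. $|X_k(0)-Y_k(0)-\delta|\le\epsilon$ for all $|k|\le2\ell^2$.*

*Proof.* By symmetry it suffices to prove the upper bound. Stop when one of the assumed bounds first fails. Let $p=\lceil(\log N)^{10}\rceil\le\varphi$, $g(v)=v_+^p$ and $\psi(y)=4\varphi y^2/\ell^6$. Set
$$v_k=X_k-Y_k-\delta-\psi(Y_k),\qquad w_k=g'(v_k),\qquad\mathcal V=\sum_{|k|\le\ell^3}g(v_k).$$
For $|k|\ge\ell^3-\ell^2$ we have $\psi(Y_k)>3\varphi$, so $w_k=0$ and there are no boundary terms. Also $|\psi'(Y_k)|\le C\varphi\ell^{-3}$.

By Itô's formula, the drift of $\mathcal V$ is at most
$$\sum_{0<k-m\le\ell^2}\Pi_{km}+\sum_k\big(3\varphi\ell^{-2}w_k+C\varphi^2\ell^{-6}g''(v_k)\big).$$
Here, with $x=X_k-X_m$ and $y=Y_k-Y_m$, both positive at almost every time,
$$\Pi_{km}=\frac{w_k-w_m}x-\frac{w_k(1+\psi'(Y_k))-w_m(1+\psi'(Y_m))}y.$$

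Put $\mu=1+\psi'(\frac{Y_k+Y_m}2)$ and $e=v_k-v_m$. Since $\psi$ is quadratic, $x=\mu y+e$ and
$$\Pi_{km}=(w_k-w_m)\frac{(1-\mu^2)y-\mu e}{xy}-\frac{\psi''}2(w_k+w_m).$$
Write $w_k-w_m=\bar g\,e$, where $0\le\bar g\le g''(v_k)+g''(v_m)$. If $|e|\ge4|1-\mu^2|y$, then $(1-\mu^2)ye\le e^2/4$. Otherwise $x\ge y/2$, and so $(1-\mu^2)ye/(xy)\le8(1-\mu^2)^2$. In both cases,
$$\Pi_{km}\le-\frac{(w_k-w_m)(v_k-v_m)}{2xy}+C\varphi^2\ell^{-6}\big(g''(v_k)+g''(v_m)\big).$$

Now $(w_k-w_m)(v_k-v_m)\ge0$. Also $xy\le(k-m+2\varphi)^2$, so $1/(xy)\ge P_\ell(k-m)/\ell$. The first terms on the right therefore sum to at most
$$-\frac1{2\ell}\sum_kw_k\sum_{0<|m-k|\le\ell^2}P_\ell(m-k)(v_k-v_m)\le-\frac1{2\ell}\sum_kw_k\Big(\frac{v_k}2-\varphi\ell^{-1/2}\Big).$$
The last step uses (4.1), $\psi\ge0$, and the fact that $w_k\neq0$ only if $v_k>0$.

Altogether, the drift of $\mathcal V$ is at most
$$\sum_kp(v_k)_+^{p-2}\Big[-\frac{v_k^2}{4\ell}+C\varphi\ell^{-3/2}v_k+Cp\varphi^2\ell^{-4}\Big]\le-\frac p{8\ell}\mathcal V+3\ell^3(\epsilon/4)^p.$$
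To see the inequality, separate the indices with $v_k\ge\epsilon/4$ from the others. Taking expectations in the stopped process $e^{p\tau/8\ell}\mathcal V(\tau)$ gives
$$\mathbb E[\mathcal V(0);\text{ no stopping}]\le3\ell^3\big(e^{-p\ell/8}(3\varphi)^p+\ell^2(\epsilon/4)^p\big)\le6\ell^5(\epsilon/4)^p.$$
By Markov's inequality, $\max_{|k|\le\ell^3}v_k(0)\le\epsilon/2$ w.o.p. Finally, $\psi(Y_k)\le\epsilon/2$ for $|k|\le2\ell^2$. ∎

### 4.2 Construction of the coupling

Fix the data of Theorem 1.2. Consider one singularity $(t,E,\zeta)=(t_j,E_j,\zeta_j)$, and put $\varrho=\rho(E)$. Give a point $(s,x)$ the local coordinates
$$\tau=N\varrho^2(s-t),\qquad a=N\int_E^x\rho.$$
In these coordinates $N\varrho\,\xi$ is a standard white noise, and the cells are unit intervals. Relabel cells and particles so that cell $k$ has center $c_0+k$ with $|c_0|\le1$. Set
$$X_k(\tau)=N\varrho(\lambda_k(s)-E),\qquad\Lambda^X_\tau(Z)=L_s(E+Z/(N\varrho)),$$
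and define $W^X$ and $\mathcal N^X$ by the same change of variables. Then
$$\mathcal N^X(x)=\max\{k:X_k\le x\}+c_0+\tfrac12-x+O(x^2/N).\tag{4.2}$$

The *box* $\mathcal B$ is the product of $[-\ell^4,0]$ with the cells $|k|\le\ell^4$. The $J$ boxes are disjoint. Let $\xi^Y$ equal $N\varrho\,\xi$ on $\mathcal B$, and let it be a fresh white noise on the rest of the cylinder. Let $Y$ be the process of Section 3 driven by $\xi^Y$. All fresh noises and initial conditions are independent of each other and of $\xi$. In particular, **the $J$ circular systems, together with their noises, are independent of each other and of $\xi$ outside the boxes.**

Let $Q^X$ be the integral (2.2) for $W_t(E)$, restricted to the complement of all $J$ boxes. Let $Q^Y$ be the integral for $W_0^Y(0)$, restricted to the complement of $\mathcal B$. Finally, let
$$W^0_\tau(Z)=-\sqrt{\frac2\beta}\int_{\mathcal B\cap\{s<\tau\}}\frac{\xi^Y(ds,da)}{Z+\mathrm i\pi(\tau-s)-a}.$$

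**Lemma 4.2.** *The variables $Q^X$ and $Q^Y$ have variance $O(\log N)$, and the following hold.*

1. *For $\tau\in[-\ell^2,0]$, $\Im Z=\ell$ and $|Z|\le2\ell^3$,*
$$\|W^X_\tau(Z)-W_\tau^0(Z)-Q^X\|_2+\|W^Y_\tau(Z)-W^0_\tau(Z)-Q^Y\|_2\le C/\ell.$$
2. *The covariance matrix of $(\Im Q^X_j/\pi)_{j\le J}$ is at least $\sigma^2\mathrm{Id}$, where $\sigma^2=(\log\ell)/(100\beta)$.*
3. *Translating $\xi^Y$ by $n$ cells, $|n|\le\ell$, changes $Q^Y$ by at most $C\ell^{-3/2}$ in $L^2$.*

These are deterministic kernel estimates, proved in the Appendix.

### 4.3 Comparison of the characteristic polynomials

Define
$$\Delta=\mathfrak m(E)+Q^X-Q^Y,\qquad\delta=\tfrac1\pi\Im\Delta-\bar Y(-\ell^2).$$
From now on, $V^\pm$ are built from $Y(0)$.

**Proposition 4.3.** *With overwhelming probability,*
$$e^{-\ell^{-1/10}}V^-(-\delta)\le e^{\Re\zeta(L_t(E)-\Delta)}\le e^{\ell^{-1/10}}V^+(-\delta).$$

*Proof.* **Step 1: the hypotheses of Lemma 4.1.** Use the filtration generated by the noise in $\mathcal B$ up to time $\tau$, together with all inputs other than the noise in $\mathcal B$. Then $\delta$ is measurable at time $-\ell^2$, and $\delta\prec1$. The $B_k$ with $|k|\le\ell^3$ are Brownian motions in this filtration, and they drive both systems.

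By (P1), the argument for (2.4) applies to $Y$ as well. Lemmas 2.1 and 3.1, applied on a time grid of mesh $N^{-10}$, show that w.o.p. $|\mathcal N^X|,|\mathcal N^Y|\le C\varphi^{1/2}$ at all times in $[-\ell^2,0]$. This gives the required bounds on the positions.

Let $\rho_X(x)=\rho(E+x/(N\varrho))/\varrho$. The identity $\mathrm{p.v.}\int\rho(x)(\lambda-x)^{-1}dx=\lambda/2$ turns (1.1) into the equation of Lemma 4.1, with
$$F_k^X=\sum_{|m-k|>\ell^2}\frac1{X_k-X_m}-\mathrm{p.v.}\!\int\frac{\rho_X(x)\,dx}{X_k-x}.$$
The part of the integral over $|x-X_k|\le\ell^2$ is $O(\ell^2/N)$. Integrating by parts against $\mathcal N^X$ shows that the rest equals the sum up to $O(\varphi^{1/2}\ell^{-2})$. The same argument with density $1$ bounds $F^Y_k$.

Proposition 2.2, Lemma 3.1 and Lemma 4.2(1) give, for $\tau$ and $Z$ as in that lemma,
$$\Lambda^X_\tau(Z)-\Lambda^Y_\tau(Z)-\Delta\prec\ell^{-1/2}.\tag{4.3}$$
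Take $Z=k+\mathrm i\ell$ and imaginary parts. Since $\bar Y(\tau)-\bar Y(-\ell^2)\prec\ell^{-3/2}$, we obtain
$$\int P_\ell(x-k)(\mathcal N^Y_\tau-\mathcal N^X_\tau)(x)\,dx-\delta\prec\ell^{-1/2}.$$
The region $|x-k|>\ell^2$ contributes $O(\varphi/\ell)$. By (4.2), the remaining integral equals
$$\sum_{|m-k|\le\ell^2}\int_{Y_m}^{X_m}P_\ell(x-k)\,dx+O(\varphi^2/\ell)=\sum_{0<|m-k|\le\ell^2}P_\ell(m-k)(X_m-Y_m)+O(\varphi^2/\ell).$$
The weights in the last sum add up to $1+O(1/\ell)$. This proves the second bound in (4.1) on the grid, and continuity extends it to all times. Lemma 4.1 now gives, w.o.p. at time $0$,
$$|X_k-Y_k-\delta|\le\epsilon\qquad\text{for }|k|\le2\ell^2.\tag{4.4}$$

**Step 2: from particles to logarithms.** Work at time $0$. Let $y\in\{0,\eta\}$ and $|x'+\delta|\le\epsilon$, and put $h(x)=\log(\mathrm iy-x)-\log(\mathrm i\ell-x)$. Let $\chi$ be a smooth cutoff at scale $\ell^2$, supported in $[-\ell^2,\ell^2]$ and equal to $1$ on the middle half.

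We have $\|((1-\chi)h)'\|_1\le C/\ell$. The integral formulas for $\Lambda^X$ and $\Lambda^Y$ therefore give
$$\Lambda^X(\mathrm iy)-\Lambda^X(\mathrm i\ell)=\sum_k(\chi h)(X_k)-\int\chi h+O(\varphi/\ell),$$
$$\Lambda^Y(x'+\mathrm iy)-\Lambda^Y(x'+\mathrm i\ell)=\sum_k(\chi h)(Y_k-x')-\int\chi h+O(\varphi/\ell).$$
Replacing $\rho_X$ by $1$ in the first line costs only $O(\ell^3/N)$.

Subtract the two lines. By (4.4) and $|(\chi h)'(x)|\le C/|x|$, the indices $|k|>4\varphi$ contribute $O(\epsilon\log\ell)$. For the other indices, the term $\log(\mathrm i\ell-\cdot)$ contributes $O(\varphi\epsilon/\ell)$. Also $\Lambda^Y(x'+\mathrm i\ell)=\Lambda^Y(\mathrm i\ell)+O(\varphi^2/\ell)$. Using (4.3) at $Z=\mathrm i\ell$, we get
$$\Lambda^X(\mathrm iy)-\Lambda^Y(x'+\mathrm iy)-\Delta=\sum_{|k|\le4\varphi}\big[\log(\mathrm iy-X_k)-\log(x'+\mathrm iy-Y_k)\big]+O(\varphi\epsilon).\tag{4.5}$$

For the lower bound, take $y=0$ and $x'=-\delta$. If $V^-(-\delta)\ne0$, each bracket is $O(\epsilon/\eta)$.

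For the upper bound, take $x'=-\delta-\epsilon\operatorname{sgn}b$. When $y=0$, the imaginary part of each bracket is $\pi(\mathbf 1_{X_k>0}-\mathbf 1_{Y_k>x'})$. By (4.4), its product with $b$ is nonpositive. For the real part, (2.3) gives $\Re\Lambda^X(0)\le\Re\Lambda^X(\mathrm i\eta)+C\eta$, and we apply (4.5) with $y=\eta$. Each bracket is again $O(\epsilon/\eta)$.

Since $\gamma\ge0$ and $\varphi\epsilon/\eta+\eta=o(\ell^{-1/10})$, both bounds follow. ∎

### 4.4 Averaging over the translation

Write
$$-\delta=-\tfrac1\pi\Im(\mathfrak m(E)+Q^X)+\Theta,\qquad\Theta=\tfrac1\pi\Im Q^Y+\bar Y(-\ell^2).$$
The variable $\Theta$ is correlated with $Y$. The next lemma shows that Gaussian smoothing removes this dependence. Put $c'=\frac1{20}\min(1,2/\beta)$.

**Lemma 4.4.** *Let $G$ be an independent standard Gaussian variable, and let $u$ be deterministic with $|u|\le\varphi$. For $V\in\{V^+,V^-\}$,*
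$$\mathbb EV(u+\Theta+\sigma G)=(1+O(\ell^{-c'}))\,\mathbb E^\circ V(0).$$

*Proof.* Let $g_\sigma$ be the density of $\sigma G$. The left side equals
$$\sum_{n\in\mathbb Z}\int_0^1\mathbb E\big[V(x+n)\,g_\sigma(x+n-u-\Theta)\big]dx.$$
Since $\Theta\prec1$, the terms with $|n|>\ell$ are negligible. By (P2), the $n$-th expectation equals $\mathbb E[V(x)g_\sigma(x+n-u-\Theta_n)]$, where $\Theta_n$ is computed from the translated noise.

By Lemma 4.2(3), w.o.p. $|\Theta_n-\Theta|\le1/\ell$ for all $|n|\le\ell$. Poisson summation then gives, w.o.p. and uniformly in $x\in[0,1]$,
$$\sum_{|n|\le\ell}g_\sigma(x+n-u-\Theta_n)=1+O(\ell^{-1}+e^{-2\pi^2\sigma^2})=1+O(\ell^{-c'}).$$
Finally, $\int_0^1\mathbb EV(x)\,dx=\mathbb E^\circ V(0)$ by (P3). ∎

## 5. Proofs of main theorems

### 5.1 Fisher–Hartwig asymptotics

*Proof of Theorem 1.2.* Let $\mathcal Z$ be the expectation in the theorem. Using (2.1), write $\mathcal S$ as its mean plus a Wiener integral. Let $\mathcal S^{\rm out}$ be obtained by deleting the boxes from that integral.

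The polynomials $U_{n-1}(x/2)$ are uniformly bounded in the bulk, and each box has area $O(\ell^8/N^2)$. So (2.6) gives
$$\|\mathcal S-\mathcal S^{\rm out}\|_2\le C\ell^4(\log N)^2/D.$$
With Corollary 2.3, this shows that $|S-\mathcal S^{\rm out}|\le1/\ell$ w.o.p. Put
$$H=\mathcal S^{\rm out}+\sum_j\Re\zeta_j(\mathfrak m(E_j)+Q_j^X).$$
This Gaussian variable depends only on $\xi$ outside the boxes. Its mean and standard deviation are $O((\log N)^3)$.

The $Q_j^Y$ depend only on the fresh noises, so they are independent of $\lambda$ and of each other. Hence
$$\mathcal Z\prod_j\mathbb Ee^{\Re\zeta_jQ_j^Y}=\mathbb E\exp\Big(H+(S-\mathcal S^{\rm out})+\sum_j\Re\zeta_j(L_{t_j}(E_j)-\Delta_j)\Big).$$
By Proposition 4.3, up to factors $1+O(\ell^{-1/10})$, this lies between the two quantities
$$\mathbb E\Big[e^H\prod_jV_j^\pm(-\delta_j)\Big].\tag{5.1}$$

Reweight the measure by $e^H/\mathbb Ee^H$. The circular systems keep their joint law, and they remain independent of the vector $(-\frac1\pi\Im(\mathfrak m(E_j)+Q_j^X))_j$. That vector is still Gaussian with the same covariance, and its mean is $O((\log N)^4)$. By Lemma 4.2(2), it has the law of $(u_j+\sigma G_j)_j$. Here the $G_j$ are independent standard Gaussians, and $u$ is an independent Gaussian vector with $|u_j|\le\varphi$ w.o.p.

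Conditionally on $u$, the expectation (5.1) factorizes over $j$. Lemma 4.4, Lemma 3.2 and (3.1) now give matching upper and lower bounds:
$$\mathcal Z=(1+O(\ell^{-c'}))\,\mathbb Ee^H\prod_j\frac{\mathcal G_\beta(\zeta_j)M^{|\zeta_j|^2/2\beta}}{\mathbb Ee^{\Re\zeta_jQ_j^Y}}.\tag{5.2}$$

It remains to evaluate the Gaussian factors. For each $j$, multiply numerator and denominator by $\mathbb Ee^{\Re\zeta_jW^{0}_{0}(\mathrm i\ell)}$, with $W^0$ taken in the $j$-th box. These box integrals are independent of each other, of $H$, and of the $Q^Y_j$. Put $z_j=E_j+\mathrm i\ell/(N\rho(E_j))$. Lemma 4.2(1) gives
$$\frac{\mathbb Ee^H}{\prod_j\mathbb Ee^{\Re\zeta_jQ^Y_j}}=(1+O(\varphi/\ell))\,\frac{\mathbb E\exp\big(\mathcal S+\sum_j\Re\zeta_j(\mathfrak m(E_j)+W_{t_j}(z_j))\big)}{\prod_j\mathbb Ee^{\Re\zeta_jW^Y_0(\mathrm i\ell)}}.$$
By (1.2) and (2.6), replacing $z_j$ by $E_j$ in the cross covariances costs $O(\varphi\ell/D)$.

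For the diagonal terms, note that $1-|\omega(z_j)|^{-2}=(1+O(\ell/N))\,\ell/(\pi N\rho(E_j)^2)$. So (1.2) and (3.2) give
$$\operatorname{Var}\Re\zeta_jW_{t_j}(z_j)=\frac{|\zeta_j|^2}\beta\log\frac{\pi N\rho(E_j)^2}\ell-\frac1\beta\Re\big[\zeta_j^2\log(1-e^{-2\mathrm i\theta_j})\big]+O(\ell/N),$$
$$\operatorname{Var}\Re\zeta_jW^Y_0(\mathrm i\ell)=\frac{|\zeta_j|^2}\beta\log\frac M{4\pi\ell}+O(\ell/M).$$
In (5.2), the scales $\ell$ and $M$ cancel. Since $4\pi^2\rho(E_j)^2=4\sin^2\theta_j$, the $j$-th diagonal factor is $\mathcal Z_N(\zeta_j,E_j)$. The total error is $O(\ell^{-c'})=O(D^{-c_\beta})$. ∎

### 5.2 Proofs of Theorems 1.1 and 1.3

In this section $D=(\log N)^A$. The two deductions follow the methods of [Ber] and [CFLW].

*Proof of Theorem 1.1.* We may assume $\zeta\ne0$. For $\mathbf p=(t,E)$, let $\Phi^k(\mathbf p)=\Re\zeta W_t(E+\mathrm ie^{-k})$, where $0\le k\le\infty$. By (1.2), on compact sets,
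$$\operatorname{Cov}(\Phi^k(\mathbf p),\Phi^{k'}(\mathbf q))=-v\log\max(|\mathbf p-\mathbf q|,e^{-k},e^{-k'})+O(1),\qquad v=|\zeta|^2/\beta<2d.$$
Let $k_N=\lfloor\log(N/D)\rfloor$. Let $e_1$ and $e_2$ be the exponentials of $\Re\zeta L$ and of $\Phi^{k_N}$, each normalized to have mean one. By the construction of subcritical GMC [Ber, Sha], $\int\psi e_2\to\mu_\zeta(\psi)$ in $L^1$. It therefore suffices to show that $\int\psi(e_1-e_2)\to0$ in $L^1$.

Let $\Gamma$ be a linear combination of boundedly many $\Phi^k(\cdot)$ with $k\le k_N$ and bounded coefficients. The corresponding logarithms belong to $\mathscr F_D$. By Corollary 2.3, Theorem 1.2 remains true with $S$ replaced by $\mathcal S$ on its left side. For $|\mathbf p-\mathbf q|\ge D/N$ and $i,i'\in\{1,2\}$, it gives
$$\mathbb E[e_i(\mathbf p)e_{i'}(\mathbf q)e^\Gamma]=(1+o(1))\exp\Big(\operatorname{Cov}(\Psi_i(\mathbf p),\Psi_{i'}(\mathbf q))+\operatorname{Cov}(\Psi_i(\mathbf p)+\Psi_{i'}(\mathbf q),\Gamma)+\tfrac12\operatorname{Var}\Gamma\Big),\tag{5.3}$$
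where $\Psi_1=\Phi^\infty$ and $\Psi_2=\Phi^{k_N}$. The analogous formula holds with a single factor $e_i(\mathbf p)$.

Choose $\alpha\in(1,2)$ so that $\nu=v(1-(2-\alpha)^2/2)<d$. For fixed $n$, let $\mathsf g(\mathbf p)$ be the indicator that $\Phi^k(\mathbf p)\le\alpha vk$ for all $n\le k\le k_N$. The exponential Markov inequality with $\Gamma=(\alpha-1)\Phi^k(\mathbf p)$ gives
$$\mathbb E[e_i(\mathbf p);\ \Phi^k(\mathbf p)>\alpha vk]\le Ce^{-(\alpha-1)^2vk/2}.\tag{5.4}$$
Inserting $\mathsf g$ therefore costs $O(e^{-cn})$ in $L^1$. We claim that the second moment of $\int\psi\,\mathsf g\,(e_1-e_2)$ tends to zero as $N\to\infty$. Expand it as a double integral, and put $r=|\mathbf p-\mathbf q|$.

*Pairs with $r<D/N$.* Use $\mathsf g(\mathbf p)\le e^{(2-\alpha)(\alpha vk-\Phi^k(\mathbf p))}$ with $k=k_N$. Theorem 1.2 with exponent $2\zeta$, or a Gaussian computation when $i=2$, gives $\mathbb E[e_i(\mathbf p)^2\mathsf g(\mathbf p)]\le N^\nu D^C$. By Cauchy–Schwarz, these pairs contribute at most $N^{\nu-d}D^C\to0$.

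*Domination for $r\ge D/N$.* Use the same bound on $\mathsf g$ with $k=\lfloor\log(1/r)\rfloor$ when $k\ge n$, and $\mathsf g\le1$ otherwise. By (5.3),
$$\mathbb E[e_i(\mathbf p)e_{i'}(\mathbf q)\mathsf g(\mathbf p)\mathsf g(\mathbf q)]\le C_nr^{-\nu},\tag{5.5}$$
and the right side is integrable.

*Fixed $\mathbf p\ne\mathbf q$.* As in (5.4), dropping the constraints with $k>n'$ changes the left side of (5.5) by at most $C_{\mathbf p,\mathbf q}e^{-cn'}$. By (5.3), the weighted law of the finitely many remaining variables converges to a multiple of a Gaussian law. This limit does not depend on $(i,i')$, and it gives no mass to the boundary of the constraints. So the four terms of the expansion cancel as $N\to\infty$.

Dominated convergence proves the claim. Letting $n\to\infty$ completes the proof. ∎

*Proof of Theorem 1.3.* Let $\mathsf M=\max_{\mathcal A}\Re\zeta L$, and let $\mu_N^\gamma$ be the normalized measure of Theorem 1.1 with exponent $\gamma\zeta$. For $0<\gamma'<\gamma<2\sqrt\beta$, Theorem 1.2 gives
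$$\mu_N^\gamma(\mathcal A)\le CN^{(\gamma'^2-\gamma^2)/2\beta}e^{(\gamma-\gamma')\mathsf M}\mu_N^{\gamma'}(\mathcal A).$$
Both masses converge to subcritical chaos masses, which are almost surely finite and positive. Hence $\mathsf M\ge\frac{\gamma+\gamma'}{2\beta}\log N-O_{\mathbb P}(1)$. Letting $\gamma',\gamma\uparrow2\sqrt\beta$ gives the lower bound.

For the upper bound, cover a neighborhood of $\mathcal A$ by a grid of mesh $N^{-1-\varepsilon}$. By (2.4), w.o.p. the particles move by at most $N^{-1-\varepsilon/3}$ between grid times.

If $\zeta=\pm\mathrm i$, monotonicity of the counting function bounds $\mathsf M$ by the maximum over the grid plus a constant.

If $\zeta=1$, use (2.3) with $y=1/N$, together with $\sum_k|E+\mathrm i/N-\lambda_k|^{-1}\le N\varphi\log N$. These bound $\mathsf M$ by the grid maximum of $\Re L_t(E+\mathrm i/N)$ plus a constant. This quantity is the $P_{1/N}$-average of $\Re L_t$ over $\mathbb R$. Since $\|\Re L_t\|_{L^2(\mathbb R)}=\pi\|\mathcal N_t\|_{L^2(\mathbb R)}$, restricting the average to a fixed bulk neighborhood of $E$ changes it by $o(1)$ w.o.p.

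In every case, Theorem 1.2 and Jensen's inequality bound the exponential moment of order $2\sqrt\beta$ at a grid point by $CN^2$. A union bound over the $O(N^{2+2\varepsilon})$ grid points gives $\mathsf M\le(2+2\varepsilon)\beta^{-1/2}\log N$ with probability tending to one. ∎

## Appendix. Kernel estimates

*Proof of Lemma 4.2.* We work in local coordinates $(s,a)$ and omit the factor $-\sqrt{2/\beta}$. The kernel of $W^X_\tau(Z)$ is $1/(N\varrho(z_r-x))$, where $z=E+Z/(N\varrho)$ and $r=(\tau-s)/(N\varrho^2)$. We have
$$z_r=z\cosh\tfrac r2+\sqrt{z^2-4}\,\sinh\tfrac r2,\qquad\sqrt{E^2-4}=2\pi\mathrm i\varrho.$$
For $|s|,|a|\le\ell^6$, it follows that
$$N\varrho(z_r-x)=Z+\mathrm i\pi(\tau-s)-a+O(\ell^{12}/N).\tag{A.1}$$

*Inside the box.* The box has area $O(\ell^8)$, and the denominators have modulus at least $c\ell$. The kernels of $W^X$ and $W^0$ thus differ by $O(\ell^{14}/N)$ in $L^2(\mathcal B)$. Since $|\mathsf k(Z')-1/Z'|\le C/M$ for $|Z'|\le M/2$, the kernels of $W^Y$ and $W^0$ differ by $O(\ell^4/M)$. Both errors are $O(1/\ell)$.

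*Outside the box.* Let $R=|(s,a)|\ge c\ell^4$, taking $|a|\le M/2$ on the circle. Let $E_r$ be the characteristic started at $E$. The bounds $\Im E_r\ge c(e^{r/2}-1)$ and $|E_r-E|\le C(e^{r/2}-1)$ imply
$$|E_r-x|\ge c\,(|E-x|+e^{r/2}-1).$$
Also $|\partial_zz_r|+|\partial_rz_r|\le Ce^{r/2}$ near $z=E$. On the circle, $|\mathsf k|\le C/R$ and $|\mathsf k'|\le C/R^2$.

Both kernels are therefore $O(1/R)$, with exponential decay for $|s|\ge N$. This gives the variance bounds. Moving $(\tau,Z)$ to $(0,0)$ changes either kernel by $O(\ell^3/R^2)$, except on the strip $\tau<s<0$, where one of the two kernels vanishes.

The squared $L^2$ errors are as follows:

- the displacement contributes $C\int_{R\ge c\ell^4}\ell^6R^{-4}\,ds\,da\le C\ell^{-2}$;
- the strip contributes $C\ell^2\int_{c\ell^4}^\infty a^{-2}da\le C\ell^{-2}$;
- deleting the other boxes, where $R\ge cD$, contributes $C\ell^8/D^2$.

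This proves (1).

For (2), consider the region $\{\ell^5\le-s\le\ell^6,\ |a|\le-s\}$ near the $j$-th singularity. These $J$ regions are disjoint and avoid all the boxes. By (A.1), the $j$-th region contributes to $\operatorname{Var}(\Im Q_j^X/\pi)$ at least
$$(1-o(1))\,\frac2\beta\int_{\ell^5}^{\ell^6}\!\int_{-s}^{s}\frac{s^2\,da\,ds}{(\pi^2s^2+a^2)^2}\ge\frac{\log\ell}{50\beta}.$$
On this region, the kernels of the other $Q^X_{j'}$ have norm $O(\ell^6/D)=o(1)$. Summing over the regions gives $\operatorname{Var}(\sum_jx_j\Im Q^X_j/\pi)\ge\sigma^2|x|^2$ for all $x\in\mathbb R^J$.

For (3), the translation changes the kernel by $O(\ell/R^2)$, except on two strips along the sides of the box. These strips have area $O(\ell^5)$, and the kernel is $O(\ell^{-4})$ on them. The squared $L^2$ error is $O(\ell^{-3})$. ∎

## References

[ASZ] L. Ambrosio, G. Savaré, L. Zambotti. Existence and stability for Fokker–Planck equations with log-concave reference measure. *Probab. Theory Related Fields* 145 (2009).

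[Ber] N. Berestycki. An elementary approach to Gaussian multiplicative chaos. *Electron. Commun. Probab.* 22 (2017).

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin. Fixed energy universality for generalized Wigner matrices. *Comm. Pure Appl. Math.* 69 (2016).

[BF] P. Bourgade, H. Falconet. Liouville quantum gravity from random matrix dynamics. arXiv:2206.03029.

[BLZ] P. Bourgade, P. Lopatto, O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. *Geom. Funct. Anal.* 35 (2025).

[BMP] P. Bourgade, K. Mody, M. Pain. Optimal local law and central limit theorem for β-ensembles. *Comm. Math. Phys.* 390 (2022).

[BNR] P. Bourgade, A. Nikeghbali, A. Rouault. Circular Jacobi ensembles and deformed Verblunsky coefficients. *Int. Math. Res. Not.* (2009).

[Bou] P. Bourgade. Extreme gaps between eigenvalues of Wigner matrices. *J. Eur. Math. Soc.* 24 (2022).

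[BWW] N. Berestycki, C. Webb, M. D. Wong. Random Hermitian matrices and Gaussian multiplicative chaos. *Probab. Theory Related Fields* 172 (2018).

[CES] G. Cipolloni, L. Erdős, D. Schröder. Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices. *Comm. Pure Appl. Math.* 76 (2023).

[CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? *Duke Math. J.* 170 (2021).

[Cha] C. Charlier. Asymptotics of Hankel determinants with a one-cut regular potential and Fisher–Hartwig singularities. *Int. Math. Res. Not.* (2019).

[CiL] G. Cipolloni, B. Landon. Gaussian multiplicative chaos for i.i.d. matrices. arXiv:2605.29962.

[CL1] E. Cépa, D. Lépingle. Diffusing particles with electrostatic repulsion. *Probab. Theory Related Fields* 107 (1997).

[CL2] E. Cépa, D. Lépingle. Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited. *ESAIM Probab. Stat.* 5 (2001).

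[CMNN] R. Chhaibi, P.-L. Méliot, J. Najnudel, A. Nikeghbali. Fisher–Hartwig asymptotics and critical moments for the circular beta ensemble. arXiv:2611.02205.

[FF] P. J. Forrester, N. E. Frankel. Applications and generalizations of Fisher–Hartwig asymptotics. arXiv:math-ph/0401011.

[HL] J. Huang, B. Landon. Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials. *Probab. Theory Related Fields* 175 (2019).

[Kah] J.-P. Kahane. Sur le chaos multiplicatif. *Ann. Sci. Math. Québec* 9 (1985).

[Kel] A. Keles. Non-intersecting Brownian motions and Gaussian multiplicative chaos. arXiv:2508.11505.

[Kiv] P. Kivimae. Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles. arXiv:2012.09969.

[Kra] I. Krasovsky. Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant. *Duke Math. J.* 139 (2007).

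[LN] G. Lambert, J. Najnudel. Subcritical multiplicative chaos and the characteristic polynomial of the CβE. arXiv:2407.19817.

[LP] G. Lambert, E. Paquette. Bulk asymptotics of the Gaussian β-ensemble characteristic polynomial. arXiv:2508.01458.

[LSY] B. Landon, P. Sosoe, H.-T. Yau. Fixed energy universality of Dyson Brownian motion. *Adv. Math.* 346 (2019).

[LZ] T. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158 (1988).

[SF] B.-J. Shen, P. J. Forrester. Moments of characteristic polynomials for classical β ensembles. arXiv:2502.07142.

[Sha] A. Shamov. On Gaussian multiplicative chaos. *J. Funct. Anal.* 270 (2016).

[Web] C. Webb. The characteristic polynomial of a random unitary matrix and Gaussian multiplicative chaos: the L²-phase. *Electron. J. Probab.* 20 (2015).
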